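# The sharp isoperimetric inequality for surfaces in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact minimal surface in $\mathbb R^n$ satisfies $4\pi A\le L^2$, and that every compact minimal surface in hyperbolic space $\mathbb H^n$ satisfies $4\pi A+A^2\le L^2$. There is no restriction on the codimension, the topology or the number of boundary curves. Both inequalities hold for all two-dimensional varifolds of finite mass and density at least one, with $L$ the total first variation. In $\mathbb R^n$ we determine the equality case and prove a sharp version for diffused surfaces. In all higher dimensions and codimensions we prove the conjectured Euclidean inequality up to the absolute factor $e$.

## 1. Introduction

An $m$-varifold $V$ is a Radon measure on pairs $(x,P)$, where $P$ is an $m$-plane at $x$. We identify $P$ with the orthogonal projection onto it. The weight of $V$ is $\|V\|$, and its first variation is $\delta V(X)=\int\operatorname{div}_PX\,dV$; see [All]. Let $\mathbf M(V)$ and $\mathbf L(V)$ be the total masses of $\|V\|$ and $\|\delta V\|$.

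We say that $V$ has *density at least one* if the lower density $\Theta^m_*(\|V\|,x)$ is at least $1$ for $\|V\|$-almost every $x$. A compact immersed submanifold $\Sigma$ with mean curvature vector $H$ defines such a varifold, with
$$\mathbf M=|\Sigma|,\qquad \mathbf L\le|\partial\Sigma|+\int_\Sigma|H| .$$

Let $2\le m\le n$, and let $\omega_m$ be the volume of the unit $m$-ball. Allard [All] and Michael–Simon [MS] bounded $\mathbf M^{m-1}$ by a multiple of $\mathbf L^m$. The conjectured sharp form is
$$\mathbf L(V)^m\ge m^m\omega_m\,\mathbf M(V)^{m-1}.\tag{1}$$

### Previous results

For two-dimensional minimal surfaces, (1) reads $4\pi A\le L^2$. Carleman [Ca] proved it for discs in 1921. It was extended to surfaces with connected boundary (Reid, Hsiung) and to annuli (Osserman–Schiffer, Feinberg); see [Os]. Li–Schoen–Yau [LSY] and Choe [Ch] treated weakly and radially connected boundaries. Stone [St] proved $2\sqrt2\,\pi A\le L^2$ without topological assumptions. In $\mathbb H^n$, Choe and Gulliver [CG] proved $4\pi A+A^2\le L^2$ when the boundary is radially connected.

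For general $m$, Almgren [Alm] proved (1) for area minimizers. Brendle [Br] proved it for submanifolds of codimension at most two, and Han and Xu [HX] recently reached codimension four. Tsiamis [Ts] and Santilli [Sa] extended Brendle's theorem to large classes of rectifiable varifolds. In arbitrary codimension, sharp $L^p$ Sobolev inequalities are known on minimal submanifolds for $2\le p<m$ [CM, XZ], but (1) corresponds to $p=1$.

Menne and Scharrer [MeS] proved an isoperimetric inequality for *diffused* surfaces, that is, varifolds with no density bound. Their upper and lower bounds for its best constant differ by a factor greater than $m5^m$.

### New results

In Theorems A–D we assume $\mathbf M(V)+\mathbf L(V)<\infty$. The ambient dimension $n$ is arbitrary.

**Theorem A.** *Every $2$-varifold $V$ in $\mathbb R^n$ of density at least one satisfies*
$$4\pi\,\mathbf M(V)\le\mathbf L(V)^2 .$$
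*If $V\ne0$, equality holds exactly when $V$ is a flat round disc of multiplicity one.*

**Theorem B.** *Every $2$-varifold $V$ in $\mathbb H^n$ (curvature $-1$) of density at least one satisfies*
$$4\pi\,\mathbf M(V)+\mathbf M(V)^2\le\mathbf L(V)^2 .$$
*Totally geodesic round discs give equality.*

To my knowledge, Theorem A was open for smooth minimal surfaces in $\mathbb R^n$ with $n\ge7$, and Theorem B was open for smooth minimal surfaces in $\mathbb H^3$.

The inequality in Theorem A is a special case of an inequality for diffused surfaces. Define the spherical Hausdorff content by
$$\mathcal C^m(E)=\inf\Big\{\sum_i\omega_mr_i^m:\ E\subset\bigcup_iB(a_i,r_i)\Big\}.$$

**Theorem C.** *For every $m$-varifold $V$ in $\mathbb R^n$ and every Borel set $E$ of finite content,*
$$m\,\|V\|(E)\le e^{\frac12-\frac1m}\Big(\frac{\mathcal C^m(E)}{\omega_m}\Big)^{1/m}\mathbf L(V).$$
*For $m=2$ the constant is sharp, as a flat disc shows.*

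**Theorem D.** *Every $m$-varifold $V$ in $\mathbb R^n$ of density at least one satisfies*
$$\mathbf L(V)^m\ge e^{-1}\,m^m\omega_m\,\mathbf M(V)^{m-1}.$$

Thus the best constant $c$ in $\mathbf L\ge c\,\mathbf M^{1-1/m}$ is at least $e^{-1/m}$ times the Euclidean one. This bound is asymptotically sharp as $m\to\infty$, uniformly in the codimension. I do not remove the factor $e^{-1}$, so (1) itself remains open in general for $m\ge3$.

Section 7 gives the corresponding Sobolev inequalities and determines the constant of [MeS] within a factor $5$.

### Method and credit

In the plane, the isoperimetric inequality follows from the Ahlfors–Beurling bound for the gradient of the logarithmic potential of a set [AB, GK]. The logarithmic potential of a surface in $\mathbb R^n$ is still subharmonic along every $2$-plane, which is the computation behind the monotonicity formula. However, the planar proof of the gradient bound is no longer available.

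Our main observation, Lemma 2, is that one explicit sup-convolution enforces the sharp gradient bound while keeping the required lower bound on the Laplacian. Its proof combines the Kelvin transform with the reflection device used in doubling of variables, as in Ishii–Lions [IL].

Theorem D uses a different argument. It adapts the van Trees inequality (see [GL]) and uses the identity of Guo, Shamai and Verdú [GSV].

## 2. Two lemmas

For an $m$-plane $P$, let $\Delta_P\psi$ be the trace over $P$ of the ambient Hessian of $\psi$. A *lower support* of $u$ at $z$ is a $C^2$ function $\psi$ with $\psi\le u$ near $z$ and $\psi(z)=u(z)$.

**Lemma 1.** *Let $u$ be a locally semiconvex function on $\mathbb R^n$ or $\mathbb H^n$, and let $f\ge0$ be lower semicontinuous. Suppose that at every point $z$ there is a lower support $\psi$ of $u$ with*
$$|\nabla\psi(z)|\le\Lambda,\qquad \Delta_P\psi(z)\ge f(z)\ \text{ for all $m$-planes }P.$$
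*Then $\int f\,d\|V\|\le\Lambda\,\mathbf L(V)$ for every $m$-varifold $V$ of finite mass.*

*Proof.* By Alexandrov's theorem, $u$ has a second-order expansion almost everywhere. At such points $\nabla u=\nabla\psi$ and $\nabla^2u\ge\nabla^2\psi$. Hence $u$ is $\Lambda$-Lipschitz, and almost everywhere $\Delta_Pu\ge f$ for all $P$.

Choose smooth probability densities $\kappa_j$ on the isometry group whose supports shrink to the identity. Put
$$u_j(z)=\int u(\gamma z)\kappa_j(\gamma)\,d\gamma,\qquad f_j(z)=\int f(\gamma z)\kappa_j(\gamma)\,d\gamma .$$
Then $u_j$ is smooth and $\Lambda$-Lipschitz. Second difference quotients of $u$ along geodesics are locally bounded below, so Fatou's lemma gives $\Delta_Pu_j\ge f_j$ everywhere.

For a compactly supported cutoff $0\le\chi\le1$, testing $\delta V$ with $\chi\nabla u_j$ gives
$$\int\chi f_j\,d\|V\|\le\Lambda\,\mathbf L(V)+\Lambda\,\mathbf M(V)\sup|\nabla\chi| .$$
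Let $\chi\to1$ with $\sup|\nabla\chi|\to0$. Then let $j\to\infty$, using $\liminf f_j\ge f$. ∎

For $d\ge0$ define $r\in(0,1]$ and $\Phi(d)$ by
$$d=\frac1r-r,\qquad \Phi(d)=-\log r+\frac{1-r^2}{2}.$$
Then
$$\Phi(0)=0,\qquad \Phi'=r,\qquad \Phi''=-\frac{r^2}{1+r^2},\qquad \Phi(d)=\log d+\tfrac12+o(1)\quad(d\to\infty).\tag{2}$$
Geometrically, $\Phi(d)$ is the increment of the normalized logarithmic potential of the unit disc between two mutually inverse points at distance $d$.

For a smooth function $U$ on $\mathbb R^n$ and an $m$-plane $Q$, put
$$\mathcal A_QU=\Delta_QU-m|\nabla U|^2+2|Q\nabla U|^2 .$$
Since $m\ge2$, we have $\mathcal A_QU\le\Delta_QU$. For $m=2$,
$$\mathcal A_QU=\Delta_QU-2|Q^\perp\nabla U|^2.$$

**Lemma 2.** *Let $U$ be smooth on $\mathbb R^n$, with Hessian bounded below and $U(x)-\log|x|\to-\infty$ as $|x|\to\infty$. Then*
$$u(z)=\max_{x\in\mathbb R^n}\big[U(x)-\Phi(|x-z|)\big]$$
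*is semiconvex and $1$-Lipschitz. Let $x$ be a maximizer for $z$.*

*(a) If $x=z$, then $U$ is a lower support of $u$ at $z$.*

*(b) If $x\ne z$, there are a lower support $\psi$ of $u$ at $z$, a reflection $R$, and a number $\lambda\ge1+|x-z|^2$ such that*
$$\Delta_P\psi(z)=m+\lambda^2\,\mathcal A_{R(P)}U(x)\qquad\text{for all $m$-planes }P.$$

*Proof.* The maximum exists by (2). Since $0<\Phi'\le1$, the function $u$ is $1$-Lipschitz. In particular, every lower support has gradient of length at most $1$ at its contact point. Writing $u(z)=\sup_h[U(z+h)-\Phi(|h|)]$ shows that $u$ is semiconvex. Part (a) follows from $u\ge U$.

For (b), write $x-z=d\nu$ with $|\nu|=1$ and $d=1/r-r$. Maximality gives $\nabla U(x)=r\nu$. Set
$$R=I-2\nu\otimes\nu,\qquad\lambda=r^{-2}.$$
Then $1+d^2=\lambda-1+r^2\le\lambda$. For small $v$ define
$$\psi(z+v)=U(x+\lambda Rv)-\Phi\big(|d\nu+(\lambda R-I)v|\big).$$
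This is a lower support, because $x+\lambda Rv$ competes in the definition of $u(z+v)$.

The Hessian of $\Phi(|\cdot|)$ at $d\nu$ has eigenvalue $\Phi''=-1/(\lambda+1)$ on $\nu$ and eigenvalue $\Phi'/d=1/(\lambda-1)$ on $\nu^\perp$. It therefore equals $(\lambda R-I)^{-1}$. Consequently
$$\nabla^2\psi(z)=\lambda^2R\,\nabla^2U(x)\,R+I-\lambda R .$$
Take the trace over $P$, and let $Q=R(P)$. Since $|Q\nu|=|P\nu|$ and $\lambda r^2=1$,
$$\Delta_P\psi(z)=m+\lambda^2\Delta_QU(x)-\lambda\big(m-2|Q\nu|^2\big)=m+\lambda^2\mathcal A_QU(x).\qquad∎$$

## 3. Proof of Theorem C

**Claim.** *Let $B(a_i,r_i)$ be finitely many open balls with $s:=\sum r_i^m<e^{1-m/2}$. Let $O$ be an open set with compact closure in their union. Then $m\|V\|(O)\le\mathbf L(V)$.*

By exhaustion, the claim extends to the whole union of any countable family of balls with $\sum r_i^m<e^{1-m/2}$. Scaling then gives Theorem C.

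To prove the claim, we construct $U$ as in Lemma 2 with two properties:

1. $\mathcal A_QU\ge0$ everywhere, for all $Q$.
2. $\Delta_QU(z)\ge m$ for all $Q$ whenever $z\in O$ and $u(z)=U(z)$.

Lemma 2 then shows that Lemma 1 applies with $\Lambda=1$ and $f=m1_O$. All mollifications below are at a scale smaller than the distance from $O$ to the complement of $\bigcup B(a_i,r_i)$.

**The case $m=2$.** Define the $C^{1,1}$ function
$$\ell_r(x)=\begin{cases}\log|x|,&|x|\ge r,\\ \log r+\frac12\big(|x|^2/r^2-1\big),&|x|<r.\end{cases}$$
For $|x|>r$ we have $\Delta_Q\ell_r=2|Q^\perp x|^2/|x|^4=2|Q^\perp\nabla\ell_r|^2$. For $|x|<r$ we have $\Delta_Q\ell_r=2/r^2\ge2|\nabla\ell_r|^2$.

Let $U$ be a mollification of $\sum r_i^2\,\ell_{r_i}(\cdot-a_i)$. Since $\sum r_i^2<1$, Jensen's inequality gives $\mathcal A_QU\ge0$. Also $\Delta_QU\ge2$ on $O$. The Hessian of $U$ is bounded, and $U=s\log|x|+O(1)$ at infinity with $s<1$. So $U$ has all the required properties.

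**The case $m\ge3$.** Define the $C^{1,1}$ function
$$N_r(x)=\begin{cases}|x|^{2-m},&|x|\ge r,\\ \frac12r^{-m}\big(mr^2-(m-2)|x|^2\big),&|x|<r.\end{cases}$$
The function $\varphi=N_r$ satisfies, almost everywhere,
$$-\Delta_Q\varphi\ge\frac m{m-2}\,\frac{|Q^\perp\nabla\varphi|^2}{\varphi}.\tag{3}$$
Indeed, equality holds for $|x|>r$. For $|x|<r$ the left side is $m(m-2)r^{-m}$, while $|\nabla N_r|\le(m-2)r^{1-m}$ and $N_r\ge r^{2-m}$.

The function $(t,\xi)\mapsto|\xi|^2/t$ is convex and homogeneous of degree one. Hence (3) is preserved by positive linear combinations, by mollification, and by adding a positive constant.

Let $\varphi$ be a mollification of $\sum r_i^mN_{r_i}(\cdot-a_i)$. For $\varepsilon>0$ put
$$U=-\frac{\log(\varphi+\varepsilon)}{m-2}.$$
Then $U$ is bounded and has bounded Hessian. By (3),
$$\mathcal A_QU=\frac{-\Delta_Q\varphi}{(m-2)(\varphi+\varepsilon)}-m|Q^\perp\nabla U|^2\ge0 .$$
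On $O$ we have $-\Delta_Q\varphi\ge m(m-2)$, and therefore
$$\Delta_QU\ge\frac m{\varphi+\varepsilon}\quad\text{on }O.\tag{4}$$

Since $\varphi(x)\sim s|x|^{2-m}$ at infinity, (2) gives, uniformly for $z\in O$,
$$\lim_{|x|\to\infty}\Big[-\frac{\log\varphi(x)}{m-2}-\Phi(|x-z|)\Big]=-\frac{\log s}{m-2}-\frac12>0 .$$
Choosing first a distant point $x$ and then a small $\varepsilon$, we obtain $u>0$ on $O$. If $z\in O$ and $u(z)=U(z)$, it follows that $\varphi(z)+\varepsilon<1$. Now (4) gives property 2. This proves Theorem C. ∎

Suppose that $V$ has density at least one, and let $S=\{\Theta_*^m(\|V\|,\cdot)\ge1\}$. By the density comparison theorem [Fe, 2.10.19(3)], the spherical measure of $S$ is at most $\mathbf M(V)$. Hence $\mathcal C^m(S)\le\mathbf M(V)$, and Theorem C yields
$$\mathbf L(V)^m\ge e^{1-m/2}\,m^m\omega_m\,\mathbf M(V)^{m-1}.\tag{5}$$
For $m=2$ this is the inequality of Theorem A. It also proves Theorem D for $m\le4$.

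## 4. Equality in Theorem A

In this section and the next, $m=2$.

Let $\alpha$ be a compactly supported measure on $\mathbb R^n$ of mass at most $1$, and let $\varepsilon>0$. Put
$$D=|x-y|^2+\varepsilon^2,\qquad \zeta=\frac{x-y}D,$$
$$U(x)=\frac12\int\log D\,d\alpha(y),\qquad k_\varepsilon(x)=\int\frac{2\varepsilon^2}{D^2}\,d\alpha(y).\tag{6}$$
We have $\nabla U=\int\zeta\,d\alpha$ and $\Delta_Q(\frac12\log D)=2\varepsilon^2/D^2+2|Q^\perp\zeta|^2$. With $b=Q^\perp\nabla U(x)$, it follows that
$$\mathcal A_QU(x)\ge k_\varepsilon(x)+2\int|Q^\perp\zeta-b|^2\,d\alpha(y).\tag{7}$$
The kernel $2\varepsilon^2/D^2$ is radially decreasing and has integral $2\pi$ over a plane through $x$. The layer-cake formula and Fatou's lemma give
$$\liminf_{\varepsilon\to0}k_\varepsilon(x)\ge2\pi\,\Theta^2_*(\alpha,x).\tag{8}$$

Now suppose that equality holds in Theorem A. Scale so that $\mathbf M(V)=\pi$ and $\mathbf L(V)=2\pi$, and write $\mu=\|V\|$. By Theorem C, $\mu$ has no atoms.

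**Step 1: $\operatorname{spt}\mu$ lies in a $2$-plane or a round $2$-sphere.**

Consider the polynomials $p(y)=A|y|^2+B\cdot y+C$, with the Euclidean norm $\|p\|^2=A^2+|B|^2+C^2$. The discriminant $|B|^2-4AC$ is invariant under translations of $y$, and it is at most $2\|p\|^2$. Let $\mathcal N$ be the space of these polynomials that vanish on $\operatorname{spt}\mu$.

It suffices to show that $\dim\mathcal N\ge n-2$. Indeed, if all members of $\mathcal N$ are affine, they then cut out an affine space of dimension at most $2$. Otherwise the affine members cut out an affine space of dimension at most $3$, and one further member cuts out a sphere in it.

Suppose that $\dim\mathcal N<n-2$. By finite dimensionality, there are an open ball $O$ with $\mu(O)>0$ and a number $\delta>0$ such that
$$\int_Op^2\,d\mu\ge\delta\|p\|^2\qquad\text{for all }p\perp\mathcal N .$$
Take an open ball $O'\supset O$ and $\theta\in(\frac12,1)$. Use (6) with $\alpha=\theta\pi^{-1}\mu|_{O'}$. Then $U$ satisfies the hypotheses of Lemma 2. We have
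$$\varepsilon|\nabla U(x)|\le\tfrac12\alpha(B(x,\sqrt\varepsilon))+\sqrt\varepsilon,$$
and $\alpha$ has no atoms. So $\varepsilon|\nabla U|\le\frac14$ everywhere once $\varepsilon\le1$ is small enough.

Fix $x$ and $Q$. For $w\in Q^\perp$ put
$$p_w(y)=D\;w\cdot(Q^\perp\zeta-b)=w\cdot(x-y)-(w\cdot b)\big(|x-y|^2+\varepsilon^2\big).$$
Its discriminant is $|w|^2-4\varepsilon^2(w\cdot b)^2\ge\frac34|w|^2$, so $\|p_w\|\ge|w|/2$. The map $w\mapsto p_w$ is linear, and $\dim Q^\perp>\dim\mathcal N$. Hence $p_w\perp\mathcal N$ for some unit vector $w$, and then $\int_Op_w^2\,d\mu\ge\delta/4$.

For $y,z\in O$ we have $D\le C_O(1+|x-z|^2)$, where $C_O$ depends only on $O$. Therefore
$$(1+|x-z|^2)^2\cdot2\int|Q^\perp\zeta-b|^2\,d\alpha\ge\delta':=\frac{\delta}{4\pi C_O^2}\qquad(z\in O).$$
The number $\delta'$ does not depend on $x$, $Q$, $O'$, $\theta$ or $\varepsilon$. By (7) and the two cases of Lemma 2, Lemma 1 applies with $\Lambda=1$ and
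$$f=\min(2,k_\varepsilon)+\delta'1_O .$$
Letting $\varepsilon\to0$ and using (8), we get $2\pi\ge2\theta\mu(O')+\delta'\mu(O)$. As $\theta\uparrow1$ and $O'\uparrow\mathbb R^n$, this becomes $2\pi\ge2\pi+\delta'\mu(O)$, a contradiction.

**Step 2: $V$ is a disc.**

Let $\Pi$ be the plane or sphere from Step 1, and let $\varrho\in(0,\infty]$ be its radius. By Allard's rectifiability theorem [All, 5.5(1)], $V$ is given by a set $S\subset\Pi$ with multiplicity at least one. Theorem C gives $\pi\le\mathcal C^2(S)\le\mathcal H^2(S)$, so the multiplicity is one almost everywhere.

Split test fields into their parts tangent and normal to $\Pi$. This shows that $S$ has finite perimeter $p$ in $\Pi$ and that $\mathbf L(V)=p+2\pi/\varrho$. The classical isoperimetric inequality on $\Pi$ gives $p^2\ge4\pi^2-\pi^2/\varrho^2$. Hence
$$4\pi^2=\mathbf L(V)^2\ge4\pi^2+3\pi^2/\varrho^2 .$$
So $\Pi$ is a plane, and $S$ is a disc by the classical equality case. This completes the proof of Theorem A. ∎

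## 5. Proof of Theorem B

We replace the sup-convolution by a maximum over inversions. Use the Poincaré ball, with metric $g=w^2|dx|^2$ and $w=2/(1-|x|^2)$. Write $d_g$ for the hyperbolic distance and $\Delta^g_P$ for the trace of the hyperbolic Hessian.

For a smooth metric $h$ in the standard conformal class of $S^n=\mathbb R^n\cup\{\infty\}$, define $W_h$ on $\mathbb R^n$ and $U_h$ on the ball by
$$h=e^{-4W_h}|dx|^2=e^{-4U_h}g .$$
Thus $U_h=W_h+\frac12\log w$. The formula for the conformal change of sectional curvature gives
$$e^{-4W_h}K_h(P)=2\mathcal A_PW_h,\qquad e^{-4U_h}K_h(P)=-1+2\Delta^g_PU_h-4|P^\perp\nabla^g U_h|_g^2.\tag{9}$$

Let $\mu=\|V\|$ and $A=\mathbf M(V)>0$. Choose an open hyperbolic ball $O$ with $\mu(O)>0$, and put $\alpha=\mu|_O/\mu(O)$. Let $W$ be the Euclidean potential (6) of $\alpha$, and let $h=e^{-4W}|dx|^2$.

Since $\alpha$ is a probability measure, $W-\log|x|$ is a smooth function of $x/|x|^2$ near infinity. So $h$ extends smoothly to $S^n$. By (7) and (9), $h$ has nonnegative sectional curvature, and so does its pullback by any Möbius transformation $\phi$ of $S^n$. The same formulas give
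$$\Delta^g_PU_h\ge\tfrac12+w^{-2}k_\varepsilon,\qquad \Delta^g_PU_{\phi^*h}\ge\tfrac12 .\tag{10}$$

Define $\varrho\in(0,1)$ by $\varrho^2=A/(A+4\pi)$. Let $\rho$ be the hyperbolic radius of $\{|x|<\varrho\}$, and put
$$\tau(t)=\frac{4\pi}A\log\frac{\cosh(t/2)}{\cosh(\rho/2)} .$$
With $t=d_g(\cdot,c)$, the Hessian of $\log\cosh(t/2)$ has radial eigenvalue $1/(4\cosh^2\frac t2)$. Its other eigenvalues equal $\cosh t/(4\cosh^2\frac t2)$. The two smallest sum to $\frac12$, so
$$\Delta_P^g\,\tau(d_g(\cdot,c))\ge2\pi/A.\tag{11}$$

Let $\iota_c$ be the inversion in the sphere $\{d_g(\cdot,c)=\rho\}$. Define
$$\Xi(z,c)=U_{\iota_c^*h}(z)+\tau(d_g(z,c)),\qquad u(z)=\max_{d_g(z,c)\le\rho}\Xi(z,c).$$
The function $\Xi$ is smooth. Writing $c=\exp_z(v/w(z))$ with $|v|\le\rho$ exhibits $u$ as the maximum of a compact smooth family. Hence $u$ is locally semiconvex. If $d_g(z,c)=\rho$, then $\Xi(z,c)=U_h(z)$. In particular $u\ge U_h$.

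**The derivative in $c$.** The construction commutes with hyperbolic isometries acting on $h$, $z$ and $c$ together. So we may compute at $c=0$, where $\iota(x)=\varrho^2x/|x|^2$. Put
$$W^*=W_{\iota^*h}=W_h\circ\iota+\log(|x|/\varrho).$$
This function is smooth also at $0$. Up to additive constants,
$$\tau(d_g(z,0))=-\frac{1-\varrho^2}{2\varrho^2}\log(1-|z|^2),\qquad \Xi(z,0)=W^*(z)-\frac{\log(1-|z|^2)}{2\varrho^2}.\tag{12}$$

For $b\in\mathbb R^n$ let $S_b(x)=|x|^2b-2(b\cdot x)x$. Let $\gamma_t$ be the flow of the hyperbolic Killing field $b+S_b$. Then $\iota_{\gamma_t(0)}=\iota\circ\phi_t$, where $\phi_t=\iota\gamma_t\iota\gamma_{-t}$. Since $\iota_*b=\varrho^{-2}S_b$ and $\iota_*S_b=\varrho^2b$, the initial velocity of $\phi_t$ is
$$Z_b=(1-\varrho^2)\big(\varrho^{-2}S_b-b\big).$$

We have $W_{\phi_t^*\iota^*h}=W^*\circ\phi_t-\frac12\log|\phi_t'|$, where $|\phi_t'|$ is the conformal stretch factor. Since $\operatorname{div}S_b=-2n\,b\cdot x$, the derivative of this expression at $t=0$ and at the point $z$ is
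$$Z_b\cdot\nabla W^*+(1-\varrho^2)\varrho^{-2}\,b\cdot z .$$
By (12) and the identity $(b+S_b(z))\cdot z=(1-|z|^2)\,b\cdot z$, the derivative of $\tau(d_g(\gamma_{-t}z,0))$ is $-(1-\varrho^2)\varrho^{-2}\,b\cdot z$. Adding the two gives
$$\frac d{dt}\Big|_{t=0}\Xi(z,\gamma_t(0))=Z_b(z)\cdot\nabla W^*(z).\tag{13}$$

**Case 1: $u(z)>U_h(z)$.** A maximizer $c$ satisfies $d_g(z,c)<\rho$, so $\psi=\Xi(\cdot,c)$ is a lower support of $u$ at $z$. By (10) and (11),
$$\Delta_P^g\psi\ge\tfrac12+2\pi/A.$$
Move $c$ to $0$, so that $|z|<\varrho$. Since $|S_b(z)|=|z|^2|b|$, the linear map $b\mapsto Z_b(z)$ is invertible. Maximality and (13) force $\nabla W^*(z)=0$. Then (12) gives
$$|\nabla^g\psi(z)|_g=\frac{|z|}{2\varrho^2}\le\frac1{2\varrho}.$$

**Case 2: $u(z)=U_h(z)$.** Now $U_h$ is a lower support, and every $c$ with $d_g(z,c)=\rho$ is a maximizer. Move such a $c$ to $0$, and take $b=z/\varrho$.

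For small $t>0$ the point $\gamma_t(0)$ is closer to $z$ than $0$ is, so (13) is nonpositive. Since $Z_b(z)=-2(1-\varrho^2)b$, we get
$$0\le\partial_bW^*(z)=1/\varrho-\partial_bW_h(z).$$
Thus the derivative of $U_h$ in the hyperbolic unit direction pointing away from $c$ satisfies
$$w^{-1}\partial_bU_h(z)\le\frac{1-\varrho^2}2\Big(\frac1\varrho+\frac\varrho{1-\varrho^2}\Big)=\frac1{2\varrho}.$$
As $c$ varies, this direction is arbitrary. Hence $|\nabla^gU_h(z)|_g\le1/(2\varrho)$.

**Conclusion.** By the two cases and (10), Lemma 1 applies with
$$\Lambda=\frac1{2\varrho},\qquad f=\frac12+\min\Big(\frac{2\pi}A,\;w^{-2}k_\varepsilon\Big).$$
At $\mu$-almost every point of $O$, the Euclidean lower density of $\alpha$ is at least $w^2/A$. Let $\varepsilon\to0$, using (8), and then let $O\uparrow\mathbb H^n$. We obtain $A/2+2\pi\le\mathbf L(V)/(2\varrho)$. Therefore
$$\mathbf L(V)^2\ge\varrho^2(A+4\pi)^2=A(A+4\pi).\qquad∎$$

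## 6. Proof of Theorem D

**Proposition 3.** *Let $m\ge3$. Let $V$ be an $m$-varifold in $\mathbb R^n$ of density at least one with $\mathbf L(V)<(m-1)\mathbf M(V)<\infty$. Then*
$$\mathbf M(V)\ge E_m:=\Big(\frac{2\pi e}m\Big)^{m/2}(m-1)^{-\frac m{2m-4}}.$$

We first deduce Theorem D. By scaling, the proposition gives $\mathbf L^m\ge(m-1)^mE_m\mathbf M^{m-1}$. Stirling's lower bound gives $(2\pi e/m)^{m/2}\ge\sqrt{\pi m}\,\omega_m$. Hence, for $V\neq0$,
$$\frac{\mathbf L^m}{m^m\omega_m\mathbf M^{m-1}}\ge\sqrt\pi\,\Big(1-\frac1m\Big)^{m-\frac12}(m-1)^{-\frac1{m-2}}.$$
Both factors that depend on $m$ are increasing. At $m=4$ the right side is $27\sqrt\pi/128>1/e$, and it tends to $\sqrt\pi/e>0.65$. Together with (5), this proves Theorem D.

*Proof of Proposition 3.* By [All, 5.5(1)], $V$ is rectifiable. It is carried by a set $S$ with $\mathcal H^m(S)\le\mathbf M(V)$.

**Step 1: an extremal piece of $V$.** For a large ball $O$, minimize
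$$\mathbf L(fV)-(m-1)\mathbf M(fV)\qquad\text{over Borel functions }0\le f\le1_O .$$
This functional is weak-$*$ lower semicontinuous on $L^\infty(\|V\|)$, so a minimizer $f$ exists. Testing with a cutoff shows that the minimum is negative when $O$ is large. Hence $fV\ne0$.

Put $W=fV/\mathbf M(fV)$, $\mu=\|W\|$ and $\sigma=\|\delta W\|$. Then $\mu=\vartheta\,\mathcal H^m|_S$ is a compactly supported probability measure. Let $P=P_x$ be its approximate tangent plane.

For smooth $F\ge0$ and small $t>0$, the function $(1-tF)f$ is admissible. The product rule gives
$$\mathbf L((1-tF)W)\le\int(1-tF)\,d\sigma+t\int|P\nabla F|\,d\mu .$$
Minimality therefore implies
$$\int F\,d\sigma\le\int\big((m-1)F+|P\nabla F|\big)\,d\mu.\tag{14}$$

**Step 2: a lower bound for an estimation error.** Let $X$ have law $\mu$, and let $G$ be an independent standard Gaussian vector in $\mathbb R^n$. For $\tau>0$ put
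$$Y=X+\tau^{-1/2}G,\qquad a(Y)=\mathbb E[X\mid Y],\qquad\mathcal E(\tau)=\mathbb E|X-a(Y)|^2 .$$
We claim that
$$\frac1{\mathcal E(\tau)}\le\frac{(1+q)^2}{4q}+\frac\tau{m-q}\qquad\text{for }0<q\le1.\tag{15}$$

The function $a$ is bounded, so $\bar a(x)=\mathbb E\,a(x+\tau^{-1/2}G)$ is smooth. Let $J$ be its Jacobian matrix, and let $\beta(x)=x-\bar a(x)$. Then
$$\mathcal E(\tau)=\int|\beta|^2d\mu+C^2,\qquad C:=\big(\mathbb E|a(Y)-\bar a(X)|^2\big)^{1/2} .$$
Gaussian integration by parts gives $J(x)=\sqrt\tau\,\mathbb E[a(x+\tau^{-1/2}G)\,G^{\mathsf T}]$. Bessel's inequality for the orthonormal system $1,G_1,\dots,G_n$ then yields
$$\int|J|^2d\mu\le\tau C^2.\tag{16}$$
Here and below, matrix norms and inner products are Hilbert–Schmidt.

Take any $B>\|\beta\|_{L^2(\mu)}$. Put $b=B/\sqrt q$ and $F=|\beta|^2/(2b)+b/2$. Then
$$F\ge|\beta|,\qquad\int F\,d\mu\le B\,\frac{1+q}{2\sqrt q}.$$
Let $v=-P\nabla F/|P\nabla F|$, with $v=0$ where $P\nabla F=0$. Then $|P\nabla F|=\beta\cdot(J-I)v/b$. Testing $\delta W$ with $\beta$ and using (14), we find
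$$\int\big(m-\langle P,J\rangle\big)d\mu\le\int F\,d\sigma\le(m-1)B\,\frac{1+q}{2\sqrt q}+\int\frac{\beta\cdot(J-I)v}b\,d\mu .$$
Set $T=P+\beta v^{\mathsf T}/b$ and $t=\int\operatorname{tr}T\,d\mu$. The last inequality becomes
$$t\le(m-1)B\,\frac{1+q}{2\sqrt q}+\int\langle T,J\rangle\,d\mu.\tag{17}$$

We have $t\ge m-\sqrt q\ge m-1$. Since $v\in P$ and $|v|\le1$, we also have $|T|^2\le2\operatorname{tr}T-m+|\beta|^2/b^2$. Hence
$$\int|T|^2d\mu\le2t-(m-q)\le\frac{t^2}{m-q}.$$
Insert this and (16) into (17), and divide by $t$:
$$1\le B\,\frac{1+q}{2\sqrt q}+C\sqrt{\frac\tau{m-q}} .$$
Applying Cauchy–Schwarz and letting $B\downarrow\|\beta\|_{L^2(\mu)}$ proves (15).

**Step 3: a lower bound for the mutual information.** Let $\mathcal I(\tau)$ be the mutual information of $X$ and $Y$. The identity of Guo, Shamai and Verdú [GSV], valid whenever $\mathbb E|X|^2<\infty$, states that
$$\mathcal I(\tau)=\frac12\int_0^\tau\mathcal E(\tau')\,d\tau' .$$
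Write $\tau=m(m-1)s(s-1)$ with $s>1$, and take $q=1/(2s-1)$ in (15). Using $\frac1{m-q}\le\frac1m+\frac q{m(m-1)}$, we get
$$\frac1{\mathcal E(\tau)}\le s\big((m-1)s-m+2\big).$$
Integrating, with $d\tau=m(m-1)(2s-1)\,ds$, gives
$$\mathcal I(\tau)\ge\frac m2\Big[\frac{m-1}{m-2}\log s+\frac{m-3}{m-2}\log\big((m-1)s-m+2\big)\Big].$$
Therefore
$$\liminf_{\tau\to\infty}\Big(\mathcal I(\tau)-\frac m2\log\tau\Big)\ge-\frac m2\Big[\log m+\frac{\log(m-1)}{m-2}\Big].\tag{18}$$

**Step 4: an upper bound for the mutual information.** Put $\varepsilon=\tau^{-1/2}$ and
$$Z_\varepsilon(x,g)=\varepsilon^{-m}\int\exp\Big(\frac{g\cdot(x'-x)}\varepsilon-\frac{|x'-x|^2}{2\varepsilon^2}\Big)d\mu(x').$$
The definition of mutual information and the symmetry of $G$ give
$$\mathcal I(\tau)-\frac m2\log\tau=\mathbb E\,\xi_\varepsilon(X,G),\qquad \xi_\varepsilon(x,g):=-\tfrac12\log\big(Z_\varepsilon(x,g)Z_\varepsilon(x,-g)\big).$$
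At $\mu$-almost every $x$, the blow-ups of $\mu$ converge to $\vartheta(x)\mathcal H^m|_{P_x}$. At such points,
$$\liminf_{\varepsilon\to0}Z_\varepsilon(x,g)\ge\vartheta(x)(2\pi)^{m/2}e^{|P_xg|^2/2}.\tag{19}$$

To pass to the limit we need an integrable upper bound for $\xi_\varepsilon$. By Cauchy–Schwarz,
$$e^{-\xi_\varepsilon(x,g)}\ge Z_\varepsilon(x,0)\ge e^{-1/2}\varepsilon^{-m}\mu(B(x,\varepsilon)).$$
The monotonicity formula [All, 5.1] gives, for $\varepsilon\le1$ and $\mu$-almost every $x$,
$$\varepsilon^{-m}\mu(B(x,\varepsilon))\ge\omega_m\vartheta(x)e^{-\eta(x)},\qquad\eta(x)=\int_0^1\frac{\sigma(B(x,r))}{\mu(B(x,r))}\,dr .$$
Thus $\xi_\varepsilon\le\frac12-\log(\omega_m\vartheta)+\eta$.

A ball of radius $r$ can be covered by $C_n$ sets of diameter less than $r$. So $\int_{B(y,r)}\mu(B(x,r))^{-1}d\mu(x)\le C_n$ for every $y$, and Fubini's theorem gives $\int\eta\,d\mu\le C_n\sigma(\mathbb R^n)<\infty$. Moreover $\int\vartheta^{-1}d\mu\le\mathcal H^m(S)\le\mathbf M(V)$. Hence the positive part of our upper bound is integrable.

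Now apply the reverse Fatou lemma, (19), the identity $\mathbb E|P_XG|^2=m$, and Jensen's inequality:
$$\limsup_{\tau\to\infty}\Big(\mathcal I(\tau)-\frac m2\log\tau\Big)\le-\int\log\vartheta\,d\mu-\frac m2\log(2\pi e)\le\log\mathbf M(V)-\frac m2\log(2\pi e).$$
Comparing this with (18) gives $\mathbf M(V)\ge E_m$. ∎

## 7. Two consequences

**Corollary 4 (Michael–Simon inequality).** *Let $V$ be an $m$-varifold in $\mathbb R^n$ of density at least one, with locally bounded first variation. Put $c_2=1$ and $c_m=e^{-1/m}$ for $m\ge3$. Then for $0\le f\in C_c^\infty(\mathbb R^n)$,*
$$c_m\,m\,\omega_m^{1/m}\Big(\int f^{\frac m{m-1}}d\|V\|\Big)^{\frac{m-1}m}\le\int|P\nabla f|\,dV+\int f\,d\|\delta V\| .$$
*For $m=2$ the constant is sharp.*

*Proof.* Let $V_t$ be the restriction of $V$ to the open set $\{f>t\}$. By Allard's coarea inequality [All, 4.10], the right side is at least $\int_0^\infty\mathbf L(V_t)\,dt$. Apply Theorem A or D to each $V_t$, and then use Minkowski's integral inequality. ∎

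Following [MeS], define the maximal function
$$M_V(x)=\sup\Big\{\frac{\|V\|(\bar B(a,r))}{\omega_mr^m}:\ x\in\bar B(a,r)\Big\},$$
and put $A_d=\{M_V\ge d\}$. Let $\boldsymbol\gamma(m)$ be the least constant such that
$$\|V\|(A_d)^{1-1/m}\le\boldsymbol\gamma(m)\,d^{-1/m}\,\mathbf L(V)$$
for all $n$, all $d>0$ and all $m$-varifolds $V$ of finite mass. Menne and Scharrer proved $1\le m\omega_m^{1/m}\boldsymbol\gamma(m)\le m\,5^m3^{1/(m-1)}$.

**Corollary 5.** *For every $m\ge2$,*
$$1\le m\,\omega_m^{1/m}\boldsymbol\gamma(m)\le3e^{\frac12-\frac1m}<5 .$$

*Proof.* Let $0<d'<d$. The closed balls with $\|V\|(\bar B(a,r))\ge d'\omega_mr^m$ cover $A_d$, lie in $A_{d'}$, and have bounded radii. Vitali's covering lemma, with enlargement factor arbitrarily close to $3$, gives
$$\mathcal C^m(A_d)\le3^m\|V\|(A_{d'})/d'.$$
Let $d'\uparrow d$ and apply Theorem C to $A_d$. ∎

## References

- [AB] L. Ahlfors, A. Beurling, Conformal invariants and function-theoretic null-sets, *Acta Math.* 83 (1950).
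- [All] W. K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).
- [Alm] F. Almgren, Optimal isoperimetric inequalities, *Indiana Univ. Math. J.* 35 (1986).
- [Br] S. Brendle, The isoperimetric inequality for a minimal submanifold in Euclidean space, *J. Amer. Math. Soc.* 34 (2021).
- [Ca] T. Carleman, Zur Theorie der Minimalflächen, *Math. Z.* 9 (1921).
- [CM] J. S. Case, D. Mengesha, The sharp $L^2$-Michael–Simon inequality, arXiv:2610.12309.
- [Ch] J. Choe, The isoperimetric inequality for a minimal surface with radially connected boundary, *Ann. Scuola Norm. Sup. Pisa* 17 (1990).
- [CG] J. Choe, R. Gulliver, The sharp isoperimetric inequality for minimal surfaces with radially connected boundary in hyperbolic space, *Invent. Math.* 109 (1992).
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [GK] T. W. Gamelin, D. Khavinson, The isoperimetric inequality and rational approximation, *Amer. Math. Monthly* 96 (1989).
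- [GL] R. D. Gill, B. Y. Levit, Applications of the van Trees inequality: a Bayesian Cramér–Rao bound, *Bernoulli* 1 (1995).
- [GSV] D. Guo, S. Shamai, S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inform. Theory* 51 (2005).
- [HX] B.-X. Han, Z.-F. Xu, Optimal transport and the ABP method in higher codimension, arXiv:2608.27248.
- [IL] H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, *J. Differential Equations* 83 (1990).
- [LSY] P. Li, R. Schoen, S.-T. Yau, On the isoperimetric inequality for minimal surfaces, *Ann. Scuola Norm. Sup. Pisa* 11 (1984).
- [MeS] U. Menne, C. Scharrer, An isoperimetric inequality for diffused surfaces, arXiv:1612.03823.
- [MS] J. H. Michael, L. M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$, *Comm. Pure Appl. Math.* 26 (1973).
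- [Os] R. Osserman, The isoperimetric inequality, *Bull. Amer. Math. Soc.* 84 (1978).
- [Sa] M. Santilli, The optimal isoperimetric inequality for varifolds, arXiv:2609.24716.
- [St] A. Stone, On the isoperimetric inequality on a minimal surface, *Calc. Var. Partial Differential Equations* 17 (2003).
- [Ts] R. Tsiamis, The sharp isoperimetric inequality for varifolds in codimension two, arXiv:2609.22447.
- [XZ] Z.-F. Xu, Z.-N. Zhu, Sharp Sobolev inequalities on minimal immersions via optimal transport, arXiv:2610.13052.
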